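# The open Landau–Ginzburg/Calabi–Yau correspondence for the quintic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute all primary disk invariants of the Landau–Ginzburg model $(x_1^5+\dots+x_5^5,\mu_5)$ with twist-1 boundary markings. The answer is Walcher's hypergeometric series. This proves the open mirror conjecture stated by Aleshkin and Liu, and hence the open LG/CY correspondence for the quintic. The proof treats Tessler and Zhao's point insertion as the first of a sequence of wall-crossings, which ends at a space of real binary forms.

## 1. Introduction

### Previous results

Chiodo and Ruan [CR] proved the closed genus-zero LG/CY correspondence for the quintic. Ross–Ruan [RR] and Zhou [Zh] proved closed wall-crossing formulas with light markings. Closed correspondences in all genera have recently been announced (arXiv:2612.35375, arXiv:2612.38690).

For disks, only the Calabi–Yau side was known. Walcher [Wa] predicted, and Pandharipande, Solomon and Walcher [PSW] proved, that under the mirror map the disk potential of the real quintic is
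$$F^{CY}_{0,1}=\frac{\mathcal T^{CY}}{I_0^{CY}},\qquad \mathcal T^{CY}=2\sum_{d\text{ odd}}\frac{(5d)!!}{(d!!)^5}q^{d/2},\qquad I_0^{CY}=\sum_{d\ge0}\frac{(5d)!}{(d!)^5}q^d .$$
With $q=y^{-5}$, the analytic continuation of $\mathcal T^{CY}$ to $y=0$ is $\mathcal T^{LG}+\mathcal T_c$. Here $\mathcal T_c$ is an explicit closed period, and
$$\mathcal T^{LG}=-2\sum_{j\ge0}\frac{((2j-1)!!)^5}{(10j+3)!!}\,y^{5j+5/2}$$
([Wa], [AL, §2.3]). Following Walcher, Aleshkin and Liu [AL, §2.3.3] conjectured that $\mathcal T^{LG}/I_0^{LG}$ is the disk potential of an open FJRW theory, which had yet to be defined.

Tessler and Zhao [TZ1, TZ2] constructed such a theory by point insertion. Its invariants $\langle\sigma^{5d-2}\rangle$ count 5-spin disks with $5d-2$ boundary markings of twist 1. They proved that these vanish for even $d$. They conjectured that the remaining ones are nonzero and satisfy the correspondence. The 2026 survey [GKT] records the correspondence as a conjecture. I know of no earlier computation for any odd $d>1$.

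### New results

Let $(a)_j=a(a+1)\cdots(a+j-1)$. Put $y=-x^2$ and
$$I_0=\sum_{j\ge0}\frac{(1/5)_j^5}{(5j)!}y^{5j},\qquad I_1=\sum_{j\ge0}\frac{(2/5)_j^5}{(5j+1)!}y^{5j+1},\qquad \mathcal T=2x\sum_{j\ge0}\frac{((2j-1)!!)^5}{(10j+3)!!}y^{5j+1}.$$
Let $\Psi(s)=\sum_k\langle\sigma^k\rangle s^k/k!=s^3/3+\cdots$. To express this potential in the closed variable $\tau$, take its Legendre transform:
$$\tau=-\Psi'(s),\qquad \Phi(\tau)=\Psi(s)+\tau s .$$
Thus $\Phi$ is a power series in $\sqrt{-\tau}=s+\cdots$, and it determines $\Psi$.

**Theorem 1.** *Under the mirror map $\tau=I_1/I_0$, with $\sqrt{-\tau}=x+\cdots$, we have*
$$\Phi(\tau)=\mathcal T/I_0 .$$

In the notation of [AL], $I_k^{LG}=yI_k$. Taking $x=i\sqrt y$ gives $\mathcal T^{LG}=iy\mathcal T$. Together with the results quoted above, this gives the following.

**Corollary 2 (open LG/CY correspondence).** *The conjecture of [AL] holds with $F^{LG}_{0,1}=i\Phi$. Under the two mirror maps, $I_0^{CY}F^{CY}_{0,1}$ continues analytically to $I_0^{LG}F^{LG}_{0,1}+\mathcal T_c$.*

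**Corollary 3.** *We have $\langle\sigma^{13}\rangle=1141632/125$. For $j\ge1$, the invariant $\langle\sigma^{10j+3}\rangle$ is nonzero whenever $[10j-3,10j+3]$ contains a prime. This covers all odd $d\le23$ and infinitely many others.*

I do not prove nonvanishing for every odd $d$. Theorem 1 reduces that question to one about an explicit power series.

### Method

Point insertion glues the face where two boundary points collide to the face where an interior point reaches the boundary. On the double of the disk, this is two real roots of a polynomial becoming a conjugate pair. We continue the process by allowing $3,4,5,\dots$ points to collide. Each step changes the potential only by a shift of variables. In the end the moduli space is a weighted projective space, and the Euler number is a coefficient of $\mathcal T$.

Several ingredients come from elsewhere. Light markings are from [Ha, RR, Zh]. Coherent multisections, with forgetful and positive boundary conditions, are from [BCT]. The interpretation of Walcher's function as a critical value comes from physics [HW, Wa].

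## 2. Tools

### 2.1 Witten bundles

Let $\Delta$ be a divisor on $\mathbb P^1$ with $\deg\Delta\equiv3\pmod5$. Its multiplicities are called *twists*. Let $J^{\otimes5}=\omega^{\otimes4}(\Delta)$. The Witten space is $W=H^0(J)$, of dimension $(\deg\Delta-3)/5$.

In an affine coordinate $w$, the elements of $W$ are $4/5$-differentials $\eta=g f^{-1/5}dw^{4/5}$, where $f$ is the polynomial of $\Delta$ and $\deg g<\dim W$. For a disk we pass to the double and take real sections.

The twists at the two branches of a node are $(b,3-b)$ for an *NS node* and $(4,4)$ for a *Ramond node*. On a nodal curve, $W$ consists of sections on the components whose values agree at the Ramond nodes. Nodes on the boundary of a disk are called *real*.

We use two standard facts [BCT, TZ1, RR]. They also hold when points of $\Delta$ are allowed to collide.

**(W1)** The spaces $W$ form an orbifold vector bundle if $\Delta$ is effective apart from at most one point of twist $-1$. In particular, convergence in $W$ is locally uniform convergence of differentials on each component of the limit curve, away from the nodes and $\Delta$.

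**(W2)** Forgetting a point of twist 0 pulls back $W$.

A real section $\eta$ is *positive* at a boundary point of twist 4 if $\eta^5\sim c\,(dw/w)^4$ there, with $c>0$. This is positivity for the grading of [TZ1]. At a contracted boundary, positivity is likewise a nonempty open half-space condition.

**(W3)** *Some section is positive at all real Ramond nodes and all boundary markings of twist 4.*

To see this, take a disk component with $r\ge1$ such points. Suppose $\Delta$ has odd degree on $r'$ of the $r$ arcs between them. Then $\deg J\ge(4r+r'-8)/5>r'-2$ and $\deg J\equiv r'\pmod2$, so $\deg J\ge r'$. Choose a section with one zero in each of those arcs and no other real zero. Up to sign, it is positive at all $r$ points. Rescale these sections to match at the nodes, and extend them over the sphere components.

For a disk or a sphere, the real dimension of the moduli space minus the real rank of $W^{\oplus5}$ is
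$$v=\sum_{\text{interior markings}}2(1-a)+\sum_{\text{boundary markings}}(1-b), \tag{1}$$
where $a$ and $b$ are the twists. At a real NS node, $v=v_1+v_2+1$.

### 2.2 Orientations

Suppose all boundary twists are odd. Then [TZ1, §3] constructs an orientation $o$ of $W$ relative to the moduli space. It is independent of the labelling and has the following properties.

**(O1)** The disk with three boundary points of twist 1 is positive. So is the disk with one interior point and one boundary point.

**(O2)** At a real NS node, $o$ is the product of the outward normal, an orientation depending only on the side with even twist, and the orientation $o$ of the side with odd twist.

**(O3)** At an interior node, $o$ is the product of $o$ on the disk side and the complex orientations of everything else.

**(O4)** Adding an interior marking of twist 0 multiplies $o$ by the complex orientation of the fibre.

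Since $W\oplus W$ is canonically oriented, $o$ also orients $W^{\oplus5}$ relative to the moduli space.

### 2.3 Multisections

A *multisection* of a bundle $E$ is a continuous section of a fibrewise symmetric product $E^K/S_K$. We regard it as a family of probability measures. A *zero* is a point where one of its values is 0. Sums and direct sums are formed using product measures.

The average of the $K$ Thom classes pulls back to a rational class supported on the zeros. When the rank equals the dimension and a relative orientation is given, each compact isolated set of zeros therefore has a rational *count*. Counts are homotopy invariant and multiplicative. On a closed orbifold they add up to the Euler number. For moduli of spheres, we normalize counts by ignoring the generic stabilizer $\mu_5$.

**Convention.** Every multisection of $W^{\oplus5}$ is invariant under the sign change $\iota$ of the fifth summand. Positivity always refers to the first summand.

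If $W$ has odd real rank, then $\iota$ reverses orientation, so the count is zero.

Our spaces are quotients of compact semialgebraic sets by compact groups. They therefore have orbifold cell structures compatible with their strata.

**Lemma 4.** *Let $A\subset X$ be a closed subcomplex.*

*(a) A multisection over $A$ with values in an open subset of $E$ whose fibres are nonempty and convex extends to $X$ within that subset.*

*(b) A nowhere zero multisection over $A$ extends without zeros if $\dim(X\setminus A)<\operatorname{rank}E$.*

*(c) A nowhere zero multisection over $X\times0\cup A\times[0,1]$ extends without zeros to $X\times[0,1]$.*

*Proof.* Extend over one cell at a time, then symmetrize under its isotropy group and $\iota$. For (a), extend to a collar of the cell's boundary and contract linearly to a section in the given subset. For (b), use that symmetric products of $S^{d-1}$ are $(d-2)$-connected. For (c), use the usual retraction. ∎

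By (W3), part (a) extends positive multisections over the strata with real Ramond nodes, starting with the deepest strata. We call this *positive extension*.

Next let $Y_i$, $V_i$ and $E_0$ be bundles over $Z$. Give $Y_i$ weighted polar coordinates $(r_i,e_i)$. Consider a multisection of $E_0\oplus\bigoplus V_i$ defined near $Z\subset\bigoplus Y_i$. We call it *conical* if it has the form
$$\Big(1\oplus\bigoplus\Lambda_i(r_i)\Big)\hat\sigma(z,r,e),\qquad \hat\sigma(z,0,e)=\sigma_0(z)\oplus\bigoplus\kappa_i(e_i).$$
Here $\hat\sigma$ is continuous for $r_i\ge0$, and $\Lambda_i(r)$ is a diagonal matrix of positive powers of $r$.

**Lemma 5.** *Suppose that $\sigma_0$ has compact zero set, each $\kappa_i$ is nowhere zero, and $\operatorname{rank}V_i=\operatorname{rank}Y_i$. Then the zeros along $Z$ form an isolated set. In the product orientation, their count is $\#\sigma_0\cdot\prod\deg\kappa_i$.*

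*Proof.* Replace $\hat\sigma(z,r,e)$ by $\hat\sigma(z,\theta r,e)$ for $0\le\theta\le1$. For $\theta>0$ the result is a rescaling of the original multisection. For $\theta=0$ it is the direct sum of $\sigma_0$ and the cones on the $\kappa_i$. So this is a homotopy of multisections on $\bigoplus Y_i$. For small $r$, the $i$th component is nonzero whenever $r_i>0$, so the zero set is constant. Finally, the cone on $\kappa_i$ pulls back the Thom class of $V_i$ to $\deg\kappa_i$ times that of $Y_i$. ∎

## 3. Point insertion and critical values

We recall the construction of [TZ1, §4] for $r=5$ and $\mathfrak h=1$. Start with disks carrying $k$ boundary markings of twist 1. At a real NS node with twists $(2a,3-2a)$, separate the two sides. Move the point of twist $2a$ into the interior, where it gets twist $a$. Glue on the resulting moduli space, and repeat.

The pieces obtained are indexed by trees of disks. Each edge joins an interior point of twist $a\in\{0,1\}$ to a boundary point of twist $3-2a$. A piece has the product orientation times $(-1)^{\#\text{edges}}$.

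This procedure never produces a vertex with just one interior and one boundary point. As in the examples of [TZ1, §4.1], such vertices are omitted. Attaching them at the original markings would only add disjoint signed copies of the same space.

The boundary of the glued space consists of real Ramond nodes and contracted boundaries. The invariant $\langle\sigma^k\rangle$ of [TZ2] is the Euler number of $W^{\oplus5}$ relative to positivity along this boundary. By convexity, requiring positivity only in the first summand gives the same number.

From now on, points of equal twist are unordered. Consider all moduli spaces of disks with interior twists at most 1 and boundary twists at most 3. Choose multisections $\sigma$ of $W^{\oplus5}$ on them such that:

**(A1)** $\sigma$ is pulled back under forgetting boundary points of twist 0. At a real NS node it is the direct sum of the multisections of the two sides.

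**(A2)** $\sigma$ is positive at real Ramond nodes and contracted boundaries.

**(A3)** $\sigma$ has no zeros if $v<0$, and none on nodal disks if $v=0$.

These exist by induction on dimension. On the real NS faces, (A1) prescribes $\sigma$: cut at all such nodes, forget the boundary points of twist 0, and discard the unstable pieces, which have rank 0. This rule is consistent at corners. Positive extension handles the remaining boundary. If $v\le0$, one side of each real NS node has negative $v$, so the boundary values are nonzero. Lemma 4(b) then gives (A3).

Let $N_{l,k}$ be the count of $\sigma$ for $l$ interior and $k$ boundary points, all of twist 1. It vanishes unless $2l+k\equiv3\pmod{10}$. By (O1),
$$F(t,s):=\sum N_{l,k}t^ls^k=ts+\frac{s^3}3+(\text{terms of degree}\ge13),$$
where $\deg t=2$ and $\deg s=1$.

**Proposition 6.** *Let $S=\sqrt{-\tau}+\cdots$ solve $\partial_sF(\tau,S)=0$. Then $\Phi(\tau)=F(\tau,S)$.*

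*Proof.* By (A1), the direct sums of the $\sigma$ agree on the glued faces. By (A2), they compute $\langle\sigma^k\rangle$.

Suppose a tree has edges of twists $(0,3)$. Some vertex meets exactly one such edge, so it has $v=\pm2$. The $v$'s of the vertices add up to zero. Hence some vertex has $v<0$, and the tree contributes nothing.

Thus $\Psi$ is a sum over trees with edge weight $-1$ and vertex function $F(\tau,s+\beta)-\tau(s+\beta)$. Here $\tau$ and $\beta$ record the interior and boundary ends of edges. The standard tree expansion of a formal critical value gives
$$\Psi(s)=\operatorname*{crit}_{\tau,\beta}\big[\tau\beta+F(\tau,s+\beta)-\tau(s+\beta)\big]=\operatorname*{crit}_{\tau,S}\big[F(\tau,S)-\tau s\big].$$
At the critical point, $\partial_sF(\tau,S)=0$, $S=s+\cdots$ and $\Psi'(s)=-\tau$. ∎

## 4. Rooted curves with light points

### 4.1 The spaces

We use four kinds of curves.

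| Kind | Curve | Flat coordinate $w$ |
|---|---|---|
| $\mathsf P$ | sphere with a *root* at $\infty$ | affine coordinate |
| $\mathsf H$ | upper half-plane with a root at $\infty$ | affine coordinate |
| $\mathsf C$ | sphere with a root at $\infty$ and a *centre* at $0$ | $-i\log z$ |
| $\mathsf D$ | unit disk with a centre at $0$ | $-i\log z$ |

A *type* consists of a kind, some *heavy* points, and a number $n$ of *light* points. The heavy points and the centre have specified twists in $\{0,\dots,4\}$. The light points have twist 1 and form a divisor of degree $n$. For disks this is any real divisor on the double, so the number of light points on the boundary is not fixed.

The root has the twist in $\{-1,\dots,3\}$ that makes $\deg\Delta\equiv3\pmod 5$. For $\mathsf H$ we exclude root twist $-1$. For $\mathsf D$ we require $\deg\Delta\equiv3\pmod5$, and either a heavy boundary point or odd $n$. Contracted boundaries therefore do not occur.

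In *chamber* $N\ge1$ we use Hassett stability [Ha], with weight $1/N$ on light points and weight 1 on all other markings. Up to $N$ light points may then coincide. Unstable types are discarded.

Fix a large integer $M$. We consider only types with at most $M$ heavy and light points, counting each non-boundary point twice. All series below are taken modulo degree $>M$, where $\deg x=1$.

The *main component* is the one containing the root. For $\mathsf D$ it is the disk component nearest the centre. A node separates the curve into an *outer* part, containing the main component, and an *inner* part. The node becomes a heavy point or the centre of the outer part, and the root of the inner part. At an interior Ramond node we give it twists $4$ and $-1$ respectively. Both parts are again types, unless the node is real and Ramond.

Put $E=W^{\oplus5}$, except that for $\mathsf D$ we put $E=W^{\oplus5}\oplus L$. Here $L$ is the tangent line to the main component at $0$. Define $v$ by (1), subtracting 2 for $\mathsf D$. Then $v=v_{\rm out}+v_{\rm in}+1$ at real NS nodes, and $v=v_{\rm out}+v_{\rm in}+2$ at interior nodes.

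On components of kinds $\mathsf H$, $\mathsf C$ and $\mathsf D$, the flat coordinate is determined up to translation and positive scaling. We want the same for $\mathsf P$. So we take the real oriented blow-up along the divisors whose inner part has kind $\mathsf P$. For types of kind $\mathsf P$ we also choose a direction at the root. We use these *framed* spaces unless stated otherwise. Framing does not change the smooth locus for $\mathsf H$, $\mathsf C$ or $\mathsf D$.

To split $W$ at interior Ramond nodes, choose a *lift* $\lambda$ for each type with root twist $-1$. This is a linear map extending a value at the root to a section with twist 4 there. On a nodal curve we require $\lambda$ to be the lift of the outer part, continued by zero across an NS node and by the inner lift across a Ramond node. These conditions are affine and consistent at corners. Lifts therefore exist on the unframed spaces of chamber 1, by induction on dimension. Section 5 carries them to later chambers.

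We obtain associative splittings $E=E_{\rm out}\oplus E_{\rm in}$ at all nodes other than real Ramond nodes.

**Definition.** A *system* in chamber $N$ is a multisection $\sigma$ of $E$ for each type, such that:

**(S1)** $\sigma=\sigma_{\rm out}\oplus\sigma_{\rm in}$ at every node other than a real Ramond node.

**(S2)** $\sigma$ is positive at real Ramond nodes and at heavy boundary points of twist 4.

**(S3)** $\sigma$ is nowhere zero if $v<0$.

When $v=0$, it follows that all zeros lie on smooth curves.

### 4.2 Counts

We count zeros on three families of types. In each, all heavy twists are 1 and $v=0$. Let $l$ and $k$ be the numbers of interior and boundary heavy points.

- $G(t,s,x)$ counts kind $\mathsf H$ with root twist 1, with monomials $t^ls^kx^n$.
- $U(t,s,x)$ counts kind $\mathsf D$ with centre twist 0, with monomials $t^ls^kx^n$.
- $u(t,x)$ counts kind $\mathsf C$ with centre twist 0 and root twist 2, with monomials $t^ly^n$.

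For $\mathsf C$ we use complex orientations. For disks with distinct light points we use $(-1)^{l'}o$, where $l'$ is the number of light points inside the disk. We give $L$ its complex orientation.

**Lemma 7 (point insertion).** *This relative orientation extends over all smooth disks, in every chamber.*

*Proof.* Up to codimension 2, the only locus to cross is that of a double light point on the boundary. In chamber 1, its two sides end in two faces. On one face the bubble carries two boundary points, and on the other it carries one interior point. Both bubbles have rank 0 and root twist 1, and the outer parts coincide. By (O1) and (O2), $o$ induces the same boundary orientation on the two faces. The factor $(-1)^{l'}$ makes these orientations opposite. ∎

**Proposition 8.** *There is a system in chamber 1 with*
$$G=\partial_sF(t+y,s+x),\qquad U=F(t+y,s+x),\qquad u=t+y .$$

*Proof.* In chamber 1, light points behave like heavy points of twist 1. It therefore suffices to treat unframed spaces without light points, and then pull back.

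Call a type of kind $\mathsf H$ or $\mathsf D$ *plain* if its interior heavy twists are 1, its boundary twists are at most 3, and its centre, if any, has twist 0. We first define multisections $\sigma^0$ on plain types.

For $\mathsf H$, take the multisection $\sigma$ of §3. Its count is $\partial_sF$.

For $\mathsf D$, take $\pi^*\sigma\oplus\ell$, where $\pi$ forgets the centre and $\ell$ is a multisection of $L$. The map $\pi$ is undefined only when there are no interior heavy points and the boundary twists are $(3)$, $(0,3)$ or $(1,2)$. In these cases $W=0$, and we let $\ell$ be the unit vector pointing to the point of largest twist. On the other types, extend $\ell$ inductively so that at real NS nodes it is pulled back from the outer part. By (A1)–(A3), $\sigma^0$ satisfies (S2), (S3), and (S1) at real NS nodes.

On the fibre of $\pi$ over a smooth disk with all twists 1, $\ell$ is a vector field on that disk. When the centre reaches the boundary, the outer part has twists $(3)$ or $(1,2)$, and $\ell$ points to the node. In a half-plane chart the node is at $\infty$, so $\ell$ points inward. By Poincaré–Hopf its index is 1. By (O4), the count for $\mathsf D$ is $F$.

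It remains to impose (S1) at interior nodes. By induction on dimension, we construct a system $\sigma^1$ together with homotopies from $\sigma^0$ to $\sigma^1$ on plain types. The homotopies will preserve the properties of $\sigma^0$ just listed.

On a type that is not plain, use (S1), then positive extension, then Lemma 4(b) if $v<0$. If there is a heavy boundary point of twist 4, use positive extension on the whole space instead.

On a plain type, the homotopy is already prescribed on the real NS faces. Its end value is prescribed by (S1) on the locus $A$ of interior nodes. Extend it positively over the real Ramond faces. If $v\ge0$, extend arbitrarily. If $v<0$, extend over $A\times[0,1]$ by Lemma 4(b), using that $A$ has codimension 2, and then apply Lemma 4(c). When $v=0$ no zero crosses the boundary, so the counts do not change.

Finally, the coefficient of $t^l$ in $u$ is an Euler number on a closed moduli space. It is 1 for $l=1$. For $l>1$ it vanishes, because the bundle is pulled back under forgetting the centre. ∎

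## 5. Crossing one wall

**Proposition 9.** *Let $N\ge2$, and take a system in chamber $N-1$. There are a system in chamber $N$ and numbers $B_N,S_N\in\mathbb Q$ such that the new $G,U,u$ are obtained from the old ones by*
$$t\mapsto t+B_Ny^N,\qquad s\mapsto s+S_Nx^N .$$

*Proof.* Write $N=5m+b$ with $0\le b\le4$.

A *tail* is a component of kind $\mathsf P$ or $\mathsf H$ carrying only its root and a light divisor of degree $N$. Tails are parametrized by polynomials $w^N+a_2w^{N-2}+\dots+a_N\ne w^N$ up to positive scaling of $w$. They form a sphere $S^{2N-3}$ in the complex case and $S^{N-2}$ in the real case.

For $b\ne4$, the Witten space of a tail is the space $V$ of polynomials of degree $<m$. Write $\kappa$ for the multisection of $V^{\oplus5}$ on either sphere.

Types consisting of a single tail are unstable in chamber $N$ and disappear. Only the real tail with $b=2$ is counted, and it belongs to $G$. Its count is zero. For $N=2$ it is $1-1$, and for $N>2$ it is the Euler number of a trivial bundle on a sphere.

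For every other type, chamber $N$ is obtained from chamber $N-1$ by contracting each tail to an $N$-fold light point.

**Step 1: preparation.** In two cases we first deform the system.

If $b=4$, fix a lift on the sphere of real tails. We arrange that, at each real tail, $\sigma$ is $\sigma_{\rm out}$ continued by this lift. This is compatible with (S1) at the other nodes. It is compatible with (S2), because $\sigma_{\rm out}$ is positive at its points of twist 4.

If $b=0$, let $K\subset V^{\oplus5}$ be the line of constant polynomials in the first summand. We arrange that
$$\text{no value of }\kappa\text{ lies in }K. \tag{2}$$
The quotient $V^{\oplus5}/K$ has real rank $2N-2$ or $N-1$, which exceeds the dimension of the sphere. So Lemma 4(b) gives such a $\kappa$. The same lemma gives a nowhere zero homotopy to it from the old $\kappa$.

In both cases, extend the deformation by induction on dimension, using (S1), positive extension and Lemma 4(c). This is a homotopy of systems, so the counts are unchanged.

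**Step 2: descent.** Let $q$ be a curve in chamber $N$. Replace each $N$-fold light point by a heavy point of twist $b$. This gives a curve $q'$ in chamber $N-1$, and $W(q')\subset W(q)$. Define
$$\bar\sigma(q)=\sigma(q').$$
By (S1) and Step 1, $\bar\sigma$ is obtained by restricting $\sigma$ to the uncontracted components. This restriction is continuous by (W1), and the contraction is a quotient map. Hence $\bar\sigma$ is continuous. The lifts $\lambda$ descend in the same way, and $\bar\sigma$ satisfies (S1) and (S2).

Let $Z$ be the locus of curves with an $N$-fold light point. Away from $Z$ we have $\bar\sigma=\sigma$. If $q$ has $j_1$ interior and $j_2$ boundary $N$-fold points, then
$$v(q')=v(q)+(1-b)(2j_1+j_2). \tag{3}$$

We need the form of $\bar\sigma$ near $Z$. Near an $N$-fold point, translate the flat coordinate so that the $N$ nearby light points have sum zero. Write their monic polynomial as $f(w)=r^N\hat f(w/r)$, with $\hat f$ on the sphere of tails. Expand a section as
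$$\eta=(\xi_0+\xi_1w+\cdots)f^{-1/5}dw^{4/5}.$$
Its *jet* is $(\xi_0,\dots,\xi_{m-1})$. On $W(q)$, the jets at the $N$-fold points have common kernel $W(q')$. Comparing dimensions shows that they are jointly surjective.

In the coordinate $w/r$, the jet becomes
$$\hat\xi_i=r^{\,i-(N-4)/5}\xi_i\qquad(0\le i<m). \tag{4}$$
All these exponents are negative. By (W1) and Cauchy's formula, $\hat\xi$ extends continuously to $r=0$ in chamber $N-1$. For $b\ne4$, its value there is the restriction of $\eta$ to the tail.

Complete the jets to fibre coordinates by choosing a projection onto $E(q')$. By (S1), for $b\ne4$ the multisection $\bar\sigma$ is then conical along each stratum of smooth curves in $Z$. It has $\sigma_0=\sigma(q')$ and one factor $\kappa$ for each $N$-fold point.

**Step 3: the cases $b=2,3,4$.** By (3), $\bar\sigma$ has no zeros on $Z$ when $v\le0$. It is therefore a system with the same counts. Take $B_N=S_N=0$.

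**Step 4: the case $b=1$.** By (3), $\bar\sigma$ is a system. Tails have $v<0$, so $\kappa$ is nowhere zero. Also $\dim V^{\oplus5}=N-1$, which is the number of coefficients of $f$. Hence Lemma 5 applies along each stratum of $Z$.

We check the orientations. A contribution vanishes, by $\iota$, if $W(q')$ or the Witten space of a real tail has odd rank. Otherwise all dimensions and ranks are even, so the order of the factors does not matter.

Compare orientations where the light points are distinct and each boundary cluster consists of real points. A real tail is the side of its node with even twist. By (O2), it contributes a fixed relative orientation, independent of $q'$. Let $S_N$ be the degree of the real $\kappa$ in that orientation. By (O3), a complex tail contributes its complex orientation, multiplied by the sign $(-1)^N$ of its light points. Let $B_N$ be the degree of the complex $\kappa$.

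Thus each interior heavy point of an old zero may be replaced by an $N$-fold light point, with weight $B_N(-1)^Nx^{2N}=B_Ny^N$. Each boundary heavy point may be replaced with weight $S_Nx^N$. This is the stated substitution.

**Step 5: the case $b=0$.** Now $\bar\sigma$ may have excess zeros on $Z$. We remove them by a perturbation.

At an $N$-fold point, write $\eta^5\sim c\,w^{-N}dw^4$, so that $c=\xi_0^5$. The condition $\operatorname{Re}c>0$ is well defined, because $w$ is fixed up to positive scaling. It describes five disjoint convex sectors at an interior point, and one half-space at a boundary point.

*Claim.* There are multisections $\delta$ of the first summand $W$ that satisfy (S1), and whose values have $\operatorname{Re}c>0$ at every $N$-fold point.

We prove the claim with the extra requirement that the values are equally distributed among all choices of sectors. Use induction on dimension. Where (S1) prescribes $\delta$, both requirements hold, because the descended lifts have zero jets.

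Next extend over the loci $Z_j$ of curves with at least $j$ $N$-fold points, for decreasing $j$. To do so, pass to the compact space of curves with $j$ chosen $N$-fold points and a chosen sector at each. There the condition is open and convex. It is nonempty because the jets are jointly surjective. Where $\delta$ is already defined, take its values in the chosen sectors. Extend these by Lemma 4(a), and take the union over all choices of sectors with equal weights. The result descends to $Z_j$, because the chosen set of points is unique outside $Z_{j+1}$. Finally, extend arbitrarily outside $Z$. This proves the claim.

We now show that $Z$ has a neighbourhood in which $\bar\sigma+\varepsilon\delta$ has no zeros for any $\varepsilon>0$. Suppose not. Then there are curves $q_\nu\to q\in Z$, values $\eta_\nu$ of $\bar\sigma(q_\nu)$, and values $\eta'_\nu$ of $\delta(q_\nu)$, with
$$\eta_\nu=-\varepsilon_\nu\eta'_\nu .$$
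Fix an $N$-fold point of $q$ and pass to a subsequence. The jet of $\eta'_\nu$ converges to a jet with $\xi_0\neq0$. If $r_\nu=0$, the jet of $\eta_\nu$ vanishes, which is impossible for large $\nu$. So $r_\nu>0$ and $r_\nu\to0$.

By (4), the line spanned by $\hat\xi(\eta'_\nu)$ converges to $K$. On the other hand, a subsequence of $\hat\xi(\eta_\nu)$ converges to a value of $\kappa$. This contradicts (2).

The same limit shows that $\bar\sigma$ has no zeros near $Z$ other than on $Z$ itself. Outside a small neighbourhood of $Z$, a small perturbation preserves nonvanishing and counts, by compactness. It also preserves (S2), and (S1) holds by construction. Hence, for small $\varepsilon>0$, $\bar\sigma+\varepsilon\delta$ is a system with the old counts. Take $B_N=S_N=0$. ∎

Apply Proposition 9 for $N=2,\dots,M$, starting from Proposition 8. Then set $t=s=0$. Put
$$B=y+\sum_{N\ge2}B_Ny^N,\qquad S=x+\sum_{N\ge2}S_Nx^N .$$
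In chamber $M$, no type of kind $\mathsf H$ without heavy points is stable. Therefore
$$\partial_sF(B,S)=0,\qquad U(0,0,x)=F(B,S),\qquad u(0,x)=B. \tag{5}$$

## 6. The last chamber

Finally, we let light points collide with the centre. Define two spaces.

- For $n=5j+1$, let $X_n^{\mathsf C}$ be the space of effective divisors of degree $n$ on $\mathbb C$, other than $n[0]$, modulo $\mathbb C^*$.
- For $n=10j+3$, let $X_n^{\mathsf D}$ be the space of effective divisors of degree $n$ on $\mathbb P^1$ that are invariant under $z\mapsto1/\bar z$, modulo rotations.

Both are closed orbifolds carrying the bundle $E$. The relative orientations of §4.2 extend over them, since divisors through $0$ have codimension 2.

**Lemma 10.** *The generating series of Euler numbers are*
$$\sum_n y^n\int_{X_n^{\mathsf C}}e(E)=I_1,\qquad \sum_n x^n\int_{X_n^{\mathsf D}}e(E)=\mathcal T .$$

*Proof.* Rotation acts on the coefficients of a monic polynomial $f$ of degree $n$ with weights $1,\dots,n$. It acts on the basis $z^kf^{-1/5}dz^{4/5}$ of $W$ with weights
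$$\frac{n-4}5-k,\qquad 0\le k<\lfloor n/5\rfloor. \tag{6}$$
So $X_n^{\mathsf C}=\mathbb P(1,\dots,n)$, and the Euler number is $(2/5)_j^5/n!$.

For $\mathsf D$, write the divisor as the zero set of
$$f=\sum_{|p|\le n/2}a_pz^{-p},\qquad p\in\tfrac12+\mathbb Z,\qquad a_{-p}=\bar a_p .$$
Under the double cover of the rotation group, $a_p$ has weight $2p$. This cover contains the map $f\mapsto-f$. Using the $a_p$ with $p>0$ as complex coordinates, we get
$$X_n^{\mathsf D}=S^n/S^1=\mathbb P(1,3,\dots,n).$$
The elements of $W$ are $gf^{-1/5}dw^{4/5}$, where $g$ has the same form as $f$ with $|p|\le j-\frac12$. Hence
$$W\cong\mathcal O(1)\oplus\mathcal O(3)\oplus\dots\oplus\mathcal O(2j-1),\qquad L\cong\mathcal O(2).$$
In these complex orientations, the Euler number is $2((2j-1)!!)^5/n!!$.

To compare orientations, put one light point at $z=1$. Put the other $l'=5j+1$ points of the disk in a tight cluster near $0$. By (O1), (O3) and (O4), $o$ is then given by the complex orientations of their positions and of the jets of sections at the cluster.

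To first order at $0$, the coefficients $a_{3/2},\dots,a_{n/2}$ are an invertible complex-linear function of the elementary symmetric functions of these points. Likewise, the coefficients of $g$ with $p>0$ are an invertible complex-linear function of the jet at $0$. So $o$ is the complex orientation used above. The remaining factor is $(-1)^{l'}x^n=xy^{5j+1}$. ∎

**Proposition 11.** *In chamber $M$, we have $I_1=I_0\,u(0,x)$ and $\mathcal T=I_0\,U(0,0,x)$.*

*Proof.* We treat both cases together. Without heavy points, a stable curve is a main component with a chain of spheres leading to the centre. Contracting this chain gives a surjection onto $X_n$.

As in Step 2, $\sigma$ descends to a continuous multisection on $X_n$. Consider a divisor with multiplicity $\mu$ at $0$, and let $a\in\{0,\dots,4\}$ be the residue of $\mu$ modulo 5. There the multisection is $\sigma$ of the remaining divisor, with centre twist $a$. That type has $v=-2a$. So zeros occur only when $\mu=5i$, and they are the zeros counted by $u$ or $U$.

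The normal coordinates to this stratum are the coefficients of a monic polynomial of degree $5i$. Use jets at $0$ in the coordinate $z$, rescaled as in (4). By (W1), the rescaled jet converges to the restriction of the section to the first sphere of the chain. By (S1), the multisection is therefore conical. Its factor $\kappa$ is the descended multisection of kind $\mathsf C$ with root twist 3.

The values of this $\kappa$ come from types with $v=-2-2a<0$, so $\kappa$ is nowhere zero. Its cone is a multivalued map $\mathbb C^{5i}\to\mathbb C^{5i}$, equivariant for the fivefold cover of the rotation group.

This map pulls back the equivariant Thom class of the target to $\deg\kappa$ times that of the source. Restricting to the origin shows that $\deg\kappa$ is the ratio of the products of the weights. By (6),
$$\deg\kappa=\frac{(1/5)_i^5}{(5i)!}.$$
By (O3), the normal directions and the jets carry their complex orientations. The $5i$ light points contribute $y^{5i}$. Lemma 5 now shows that the series of Lemma 10 equal $I_0\,u(0,x)$ and $I_0\,U(0,0,x)$. ∎

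## 7. Proofs of the main results

*Proof of Theorem 1.* By (5) and Proposition 11, modulo $x^{M+1}$ we have
$$B=I_1/I_0,\qquad \partial_sF(B,S)=0,\qquad F(B,S)=\mathcal T/I_0 .$$
Recall that $S=x+\cdots$ and $\partial_sF=t+s^2+\cdots$. Hence $S$ agrees modulo $x^M$ with the critical point of Proposition 6 at $\tau=I_1/I_0$. So $\Phi(I_1/I_0)\equiv\mathcal T/I_0\pmod{x^M}$. Since $M$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 3.* Expanding Theorem 1 gives
$$\Phi=-\tfrac23(-\tau)^{3/2}(1+c\,\tau^5+\cdots),\qquad c=\frac1{45045}-\frac1{50000}.$$
Therefore $\Psi=\frac13s^3+\frac23c\,s^{13}+\cdots$, and $\langle\sigma^{13}\rangle=\frac23c\cdot13!=1141632/125$.

Now let $p\in[10j-3,10j+3]$ be prime. The coefficient of $s^{10j+3}$ in $\Psi$ is the coefficient of $x^{10j+3}$ in $\mathcal T$, plus a correction. The correction is a polynomial over $\mathbb Z[1/6]$ in the earlier coefficients of $\mathcal T$ and the coefficients of $I_0$ and $I_1$ of index at most $j$.

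All those coefficients are $p$-integral, since $p>\max(5,\,5j+1,\,10j-7)$. But $2((2j-1)!!)^5/(10j+3)!!$ is not $p$-integral. So the sum is nonzero.

The interval contains a prime for every $j\le11$, and for infinitely many $j$ by Dirichlet's theorem. ∎
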